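# Continuum many theories of existentially closed W\*-probability spaces and II₁ factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are continuum many complete theories of existentially closed W\*-probability spaces. The same holds in the QWEP class, for II₁ factors, and for Connes-embeddable II₁ factors. In particular, there are continuum many theories of type III₁ factors. The main step shows that, in sufficiently large existentially closed algebras, one formula approximately defines every countable set. It follows that the infinitely generic algebras encode true second-order arithmetic, and that neither $R$ nor $R_\infty$ is infinitely generic.

## 1. Introduction

Throughout, $\mathcal K$ is one of four classes:

1. all W\*-probability spaces $(M,\varphi)$;
2. the QWEP W\*-probability spaces;
3. all tracial von Neumann algebras;
4. the tracial QWEP, equivalently Connes-embeddable, von Neumann algebras.

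"E.c." means existentially closed in $\mathcal K$.

### Previous results

Goldbring and Houdayer proved that the e.c. members of classes 1 and 2 are III₁ factors absorbing $R_\infty$, and that they do not form an axiomatizable class [GH, §§3.2–3.3]. They found continuum many theories of III$_\lambda$ factors for $0<\lambda<1$, and three theories of III₁ factors. They asked:

- Are any two e.c. (QWEP) W\*-probability spaces elementarily equivalent? [GH, Question 3.32]
- Are there continuum many theories of III₁ factors? [GH, Question 4.9]

Boutonnet, Chifan and Ioana found continuum many theories of II₁ factors [BCI], and Peterson recently did the same for full II₁ factors [P]. These results do not separate e.c. factors.

To my knowledge, two non-elementarily equivalent e.c. algebras were not known in any of the four classes. Goldbring and Hart call this a major open question for class 4 [GHa]. It has also been asked whether $R$ is an infinitely generic embeddable factor [G2, Question 3.4], and whether the finitely and infinitely generic II₁ factors have the same theory [GJKP].

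### New results

We answer all of these questions.

**Theorem A.** *Each class $\mathcal K$ contains continuum many separable e.c. members that are pairwise not elementarily equivalent. For some fixed $n$, they are already distinguished by $\forall_n$-sentences. No two of them have ultrapowers that are isomorphic as von Neumann algebras.*

Thus there are continuum many theories of III₁ factors, even among the e.c. QWEP ones.

**Theorem B.** *There is a computable map $\alpha\mapsto\Theta_\alpha$ from sentences of second-order arithmetic to sentences about W\*-probability spaces with the following property. In every infinitely generic member of $\mathcal K$, the value of $\Theta_\alpha$ is $1$ if $\alpha$ is true and $0$ if $\alpha$ is false.*

**Corollary C.** *In each class, the finitely generic and infinitely generic theories differ. The factors $R_\infty$ and $R$ are not infinitely generic in classes 2 and 4, respectively.*

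The structure theorem [GH, Theorem 3.9(3)] excludes decompositions $Q\bar\otimes R_\infty$ with $Q$ full and not of type I. A short separate argument removes the restriction on the second factor. For II₁ factors, this conclusion was obtained in [CDI] for a particular uncountable family of e.c. factors.

**Proposition D.** *If $P\bar\otimes Q$ is e.c. and $Q$ is a full factor, then $Q$ is of type I.*

### Method

The passage from second-order arithmetic to many e.c. theories follows the classical approach of Hirschfeld and Wheeler [HW]. The new ingredient is the coding theorem, Theorem 3.6. Its proof avoids amalgamated free products, which is why it also works in the QWEP classes.

The use of property (T) for definability comes from [G1]. Arguments with direct sums of embeddings, related to Lemma 3.1, appear in [FGHS, FJP]. Lemma 3.5 uses Connes' device of perturbing a state to make it periodic.

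## 2. Preliminaries

Embeddings preserve the states and admit state-preserving conditional expectations. Equivalently, they preserve the states and intertwine the modular groups $\sigma_t$. We write $\varphi$ for the state of any space under discussion, $M_\varphi$ for the centralizer, and $E_N$ for the expectation onto $N$. Put
$$\|x\|_2=\varphi(x^*x)^{1/2},\qquad \|x\|_\#=\|x\|_2+\|x^*\|_2 .$$
Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$.

### The language

Let $S=S(M)$ be the set of contractions $x\in M$ such that
$$\|yx\|_2\le\|y\|_2\quad\text{and}\quad\|yx^*\|_2\le\|y\|_2\qquad(y\in M).$$
This set contains $\operatorname{Ball}(M_\varphi)$, and its unitaries are exactly those of $M_\varphi$. It is preserved by products, adjoints, embeddings and state-preserving expectations. Every \*-polynomial is $\|\cdot\|_\#$-Lipschitz on tuples from $S$, with a constant independent of $M$. In the tracial case, $S$ is the unit ball.

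We use the countable language of [AAGHS], with symbols for $\sigma_t$, $t\in\mathbb Q$. Its sorts are the integer multiples of $S$. In this language W\*-probability spaces form an elementary class, embeddings are as above, and ultraproducts are Ocneanu ultraproducts. The formulas we construct use only the \*-algebra operations and the state, and their variables range over $S$.

Let $\mathcal F$ be the set of formulas built from atomic formulas using rational constants, $+$, $-$, $\times$, $|\cdot|$, $\sqrt{|\cdot|}$, $\sup$ and $\inf$. It is effectively enumerated and uniformly dense in all formulas. We choose all Lipschitz constants to be integers, so that our formulas lie in $\mathcal F$.

### Results used

**(P1)** The class $\mathcal K$ is elementary. It is closed under subalgebras with state-preserving expectation, inductive limits, tensor products, and crossed products by state-preserving actions of countable amenable groups. It contains $L(\mathrm{SL}_3(\mathbb Z))$ and all hyperfinite tracial algebras. For QWEP, see [O, Proposition 4.1] and [GH, §3.3]. The latter identifies class 2 with the models of the universal theory of $R_\infty$.

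Crossed products carry the canonical state, and their canonical unitaries lie in its centralizer.

**(P2)** E.c. members are III₁ factors in classes 1 and 2, and II₁ factors in classes 3 and 4 [GH, Theorem 3.9 and §3.3; FGHS].

**(P3)** Let $M$ be a II₁ factor with its trace, or a III₁ factor with any faithful normal state. Any two trace-preserving embeddings of a separable hyperfinite tracial algebra into $(M^\omega)_\varphi$ are conjugate by a unitary of $(M^\omega)_\varphi$. This is classical in the tracial case, and is [GH, Theorem A.5] otherwise.

**(P4)** If $M$ is a $\sigma$-finite III₁ factor, any two faithful normal states on $M^\omega$ are unitarily conjugate [AH, Theorem 4.20].

**(P5)** Every member of $\mathcal K$ embeds in an infinitely generic member. Infinitely generic members are e.c., and embeddings between them are elementary. Since $\mathcal K$ has joint embedding, they all have the same theory. These are general facts about inductive classes [FGHS, §5].

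We also use that if $N\prec M$, then $M$ embeds in some ultrapower $N^{\mathcal U}$ by a map extending the diagonal embedding of $N$. This implies that an elementary substructure $N$ of an e.c. structure $M$ is e.c.: given $N\subset P\in\mathcal K$, apply existential closedness to $M\hookrightarrow N^{\mathcal U}\subset P^{\mathcal U}$.

### Rich algebras

Call $M\in\mathcal K$ **rich** if every countable system of quantifier-free equations over $M$, in countably many variables, that has a solution in an extension belonging to $\mathcal K$ has a solution in $M$. This is the classical notion of an existentially universal structure. Rich algebras are e.c.

**Lemma 2.1.** *There is a rich $M\in\mathcal K$ whose theory is the infinitely generic theory.*

*Proof.* Build a chain $(M_\xi)_{\xi<\omega_1}$ of infinitely generic members. Given $M_\xi$, well-order all countable systems over it. Consider them in turn, passing to an extension that solves the current system whenever possible, and taking inductive limits at limit steps. Let $M_{\xi+1}$ be an infinitely generic extension of the result. At limit $\xi$, take an infinitely generic extension of the inductive limit.

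The chain is elementary by (P5). Its union $M$ is complete, and every countable subset of $M$ lies in some $M_\xi$. A system solvable in an extension of $M$ was solvable when it was considered, so it has a solution in $M$. ∎

By (P2), (P3) and richness, we have:

**(U)** If $M$ is rich, any two trace-preserving embeddings of a separable hyperfinite tracial algebra into $M_\varphi$ are conjugate by a unitary of $M_\varphi$.

## 3. Defining countable sets

In this section $M$ is rich. The formulas we construct do not depend on $M$ or $\mathcal K$. Only their finite tuples of parameters do.

Say that $\rho(x;z)$ **cuts out** a nonempty set $Y\subset S$ if it vanishes on $Y$ and $\rho(x;z)\ge\operatorname{dist}_\#(x,Y)$ for all $x\in S$. In that case, every $f$ that is $L$-Lipschitz for $\|\cdot\|_\#$ satisfies
$$\inf_Y f=\inf_S(f+L\rho),\qquad \sup_Y f=\sup_S(f-L\rho).\tag{1}$$
Thus we can quantify over $Y$.

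### 3.1. Confinement to a separable subalgebra

Let $\Gamma=\mathrm{SL}_3(\mathbb Z)$, with finite generating set $\Sigma$. By property (T), there is an integer $\kappa$ such that, in every unitary representation, each vector $\eta$ is within $\kappa\sum_{s\in\Sigma}\|s\eta-\eta\|$ of its projection onto the invariant vectors. For $a=(a_s)_{s\in\Sigma}$, define
$$F(x;a)=\sup_{y\in S}\Big(\|[x,y]\|_2-2\kappa\sum_{s\in\Sigma}\|[a_s,y]\|_2\Big).$$
This formula is nonnegative and 2-Lipschitz in $x$ for $\|\cdot\|_2$.

**Lemma 3.1.** *Let $L\Gamma\subset M_\varphi$ be a trace-preserving copy, and let $a$ be its tuple of generators. Let $N\prec M$ contain $a$. Then $F(\cdot\,;a)$ vanishes on $\operatorname{Ball}(L\Gamma)$, and*
$$F(x;a)\ge\|x-E_Nx\|_2\qquad(x\in S).$$

*Proof.* Conjugation gives a unitary representation of $\Gamma$ on $L^2(M,\varphi)$. The projection $y_0$ of $y\in S$ onto the invariant vectors lies in the closed convex hull of the orbit of $y$. Hence $y_0\in(L\Gamma)'\cap M$. For $x\in\operatorname{Ball}(L\Gamma)\subset S$,
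$$\|[x,y]\|_2\le2\|y-y_0\|_2\le2\kappa\sum_s\|[a_s,y]\|_2.$$
This proves the first assertion.

Choose an embedding $j:M\to N^{\mathcal U}\subset M^{\mathcal U}$ that is diagonal on $N$. Also regard $M\subset M^{\mathcal U}$ diagonally. Define
$$\Phi:M\to(M_2(\mathbb C)\otimes M^{\mathcal U},\operatorname{tr}\otimes\varphi),\qquad \Phi(x)=\begin{pmatrix}x&0\\0&j(x)\end{pmatrix}.$$
This map preserves the state and intertwines the modular groups, so it is an embedding into a member of $\mathcal K$. Since $M$ is e.c., $\Phi$ preserves the value of the universal formula $F$.

The unitary $v=\begin{pmatrix}0&1\\1&0\end{pmatrix}$ lies in the centralizer and commutes with each $\Phi(a_s)$. Therefore
$$F(x;a)\ge\|[\Phi(x),v]\|_2=\|x-j(x)\|_2\ge\|x-E_Nx\|_2.$$
The last inequality holds because $j(x)$ is represented by elements of $N$. ∎

### 3.2. Hyperfinite subfactors

**Lemma 3.2.** *There is a formula $\rho(x;z)$ such that, for every unital copy $A\subset M_\varphi$ of $R$, some choice of $z$ cuts out $\operatorname{Ball}(A)$.*

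*Proof.* Richness, applied to $M\subset M\bar\otimes L\Gamma$, gives a copy of $L\Gamma$ in $M_\varphi$. This II₁ factor contains $R$, so by (U) we may assume $A\subset L\Gamma$. Take $a$ and a separable $N$ as in Lemma 3.1.

We claim that some unitary $k\in M_\varphi$ satisfies
$$\|[k,x]\|_2=\sqrt2\,\|x-E_Ax\|_2\qquad(x\in S(N)).\tag{2}$$

Let $A_n$ be increasing matrix subfactors generating $A$, and put $C_n=A_n'\cap M$. Since $A_n\subset M_\varphi$, we have $(M,\varphi)=(A_n,\operatorname{tr})\otimes(C_n,\varphi)$. Embed $M$, using the first copy of $C_n$, in
$$P_n=A_n\otimes\big((C_n\bar\otimes C_n)\rtimes\mathbb Z/2\big)\in\mathcal K,$$
where $\mathbb Z/2$ acts by the flip. Let $k_n$ be the flip unitary.

For $x\in M$, conjugation by $k_n$ fixes $E_{A_n}x$ and sends $x-E_{A_n}x$ to an orthogonal vector. Thus $\|[k_n,x]\|_2=\sqrt2\|x-E_{A_n}x\|_2$. It follows that $(k_n)_\omega\in\prod_\omega P_n$ satisfies (2). Richness, applied to a countable dense subset of $S(N)$, proves the claim.

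Put $\rho_0(x)=3F(x;a)+\|[k,x]\|_2$. This vanishes on $\operatorname{Ball}(A)$. For $x\in S$ and $x_0=E_Nx$,
$$\|x-E_Ax\|_2\le\|x-x_0\|_2+\|[k,x_0]\|_2\le3\|x-x_0\|_2+\|[k,x]\|_2\le\rho_0(x).$$
Take $\rho(x;a,k)=\rho_0(x)+\rho_0(x^*)$. ∎

### 3.3. An index set

Let $\Lambda$ be the group of finitely supported permutations of $\mathbb N$, so that $L\Lambda\cong R$. A **regular copy** of a group is a homomorphism $\lambda$ into $\mathrm U(M_\varphi)$ with $\varphi(\lambda_g)=0$ for $g\ne e$.

**Lemma 3.3.** *There is a formula $\gamma(x;z)$ which, for suitable $z$, cuts out $\mathbb T\lambda(\Lambda)$ for a regular copy $\lambda$ of $\Lambda$.*

*Proof.* Richness gives a regular copy $(g,h)\mapsto\lambda_g\lambda'_h$ of $\Lambda\times\Lambda$. Let $A$, $B$, $C$ be generated by $\{\lambda_g\}$, $\{\lambda'_g\}$, $\{\lambda_g\lambda'_g\}$, respectively. Each is a copy of $R$. By Lemma 3.2 and (1),
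$$q(x)=\sup_{y\in\operatorname{Ball}(B),\ w\in\operatorname{Ball}(C)}\operatorname{Re}\varphi(w^*xy)$$
is given by a fixed formula with parameters. It is 1-Lipschitz and equals $1$ on $\mathbb T\lambda(\Lambda)$.

For $x\in\operatorname{Ball}(A)$, Fourier expansion gives $\varphi(w^*xy)=\sum_g\overline{w_g}x_gy_g$. Cauchy–Schwarz then gives $q(x)\le\max_g|x_g|$. Hence
$$\operatorname{dist}_\#(x,\mathbb T\lambda(\Lambda))\le2\sqrt{2-2q(x)}\qquad(x\in\operatorname{Ball}(A)).$$
Let $\rho_A$ cut out $\operatorname{Ball}(A)$. Applying the last inequality to $E_Ax$ shows that we may take
$$\gamma(x)=\rho_A(x)+2\sqrt{|2-2q(x)+2\rho_A(x)|}.\qquad∎$$

Fix this $\lambda$.

### 3.4. Sequences of unitaries

**Lemma 3.4.** *There is a \*-monomial $W(x;z)$ with the following property. For every sequence $(u_j)_{j\in\mathbb N}$ in $\mathrm U(M_\varphi)$, there is $z\in S^4$ such that*
$$W(\zeta\lambda_g;z)=u_{g(0)}\qquad(\zeta\in\mathbb T,\ g\in\Lambda).$$

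*Proof.* Let $I=\mathbb N\sqcup\{*\}$ and form
$$P=\Big(\overline{\bigotimes}_{i\in I}(M\bar\otimes L\mathbb Z)\Big)\rtimes\operatorname{Sym}_{\rm fin}(I)\in\mathcal K.$$
Embed $M$ at position $*$. Let $\nu_g$ be the canonical unitaries, and put $s_j=\nu_{(*\,j)}$. Let $h_j$ be the generator of $L\mathbb Z$ at position $j$. Put $b_j=u_j^{(j)}h_j$, where $u_j^{(j)}$ is the copy of $u_j$ at position $j$.

These unitaries lie in the centralizer and have the following properties:

- $(\nu_g)_{g\in\Lambda}$ is a regular copy of $\Lambda$.
- Each of $(h_j)$ and $(b_j)$ is a sequence of commuting independent Haar unitaries.
- $\nu_gh_0\nu_g^*=h_{g(0)}$ and $\nu_gs_0\nu_g^*=s_{g(0)}$ for $g\in\Lambda$.
- $u_j=s_jb_jh_j^*s_j^*$.

These are countably many quantifier-free conditions over $M$. By richness, we may take all the unitaries in $M_\varphi$.

By (U), there are $r,t\in\mathrm U(M_\varphi)$ with $r\lambda_gr^*=\nu_g$ for all $g$ and $th_jt^*=b_j$ for all $j$. Write $y=rxr^*$, and define
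$$W(x;r,t,s_0,h_0)=(ys_0y^*)\;t(yh_0y^*)t^*\;(yh_0^*y^*)\;(ys_0^*y^*).$$
At $x=\zeta\lambda_g$, with $j=g(0)$, this equals $s_jb_jh_j^*s_j^*=u_j$. ∎

### 3.5. Elements outside the centralizer

**Lemma 3.5.** *For every $\varepsilon>0$ there is an integer $K$, depending only on $\varepsilon$, with the following property. For every sequence $(x_j)$ in $S$, there are $b\in S$ and $u_j,u_j'\in\mathrm U(M_\varphi)$ such that*
$$\Big\|x_j-\tfrac{K^2}{2}\,b^*(u_j+u_j')b\Big\|_2\le\varepsilon\qquad\text{for all }j.$$

*Proof.* Every contraction in a finite von Neumann algebra is the average of two unitaries. In the tracial classes we may therefore use any $K$, with $b=K^{-1}1$. Assume now that $\mathcal K$ is class 1 or 2.

*Step 1: uniform modular continuity.* Let $\xi$ be the cyclic vector, $\Delta$ the modular operator, and $x\in S$. Then $x\xi=x'\xi$ for a contraction $x'\in M'$. Hence
$$\|\Delta^{1/2}x\xi\|=\|x^*\xi\|\le1,\qquad\|\Delta^{-1/2}x\xi\|=\|x'^*\xi\|\le1.$$
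Since $s^2\le e^s+e^{-s}$, we get $\|(\log\Delta)x\xi\|^2\le2$. Thus
$$\|\sigma_t(x)-x\|_2\le\sqrt2\,|t|.\tag{3}$$

*Step 2: a perturbed state.* Choose $T>0$ with $1/T\in\mathbb N$ and $\sqrt2\,T+\sqrt{12T}\le\varepsilon$. Choose an integer $K\ge e^{\pi/T}$.

Embed $M\rtimes_{\sigma_T}\mathbb Z$ in an e.c. member $P_0$ of $\mathcal K$, and let $P=P_0^\omega$. Write the canonical Haar unitary of the crossed product as $U=e^{iTH}$, where $H\in W^*(U)\subset P_\varphi$ and $0\le H\le2\pi/T$. Define a state on $P$ by
$$\psi=\varphi(e^{-H}\,\cdot\,)/\varphi(e^{-H}).$$
Then
$$K^{-2}\varphi\le\psi\le K^2\varphi,\qquad \sigma_t^\psi=\operatorname{Ad}(e^{-itH})\circ\sigma_t.$$
For $x\in S(M)$ we have $\sigma_T^\psi(x)=x$. Therefore
$$\tilde x=\frac1T\int_0^T\sigma_t^\psi(x)\,dt$$
is a contraction in $P_\psi$.

*Step 3: $\tilde x$ is close to $x$.* For $0\le t\le T$, we have $e^{itH}=f(U)$, where $f(e^{i\theta})=e^{i\theta t/T}$ for $0\le\theta<2\pi$. Its Fourier coefficients satisfy
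$$|\hat f(n)|\le\min\Big(1,\frac1{\pi|n-t/T|}\Big)\le\frac1{|n|}\qquad(n\ne0).$$
Left and right multiplication by $x$ are $\|\cdot\|_2$-contractive. So we have a $\|\cdot\|_2$-convergent expansion
$$[f(U),x]=\sum_{n\ne0}\hat f(n)\big(\sigma_{nT}(x)-x\big)U^n.$$
Its terms are orthogonal. By (3),
$$\|[f(U),x]\|_2^2\le\sum_{n\ne0}\frac{\min(2n^2T^2,4)}{n^2}\le12T.$$
Consequently
$$\|\sigma_t^\psi(x)-x\|_2\le\|\sigma_t(x)-x\|_2+\|[f(U),x]\|_2\le\varepsilon,$$
and so $\|\tilde x-x\|_2\le\varepsilon$.

*Step 4: returning to $\varphi$.* By (P2) and (P4), there is a unitary $c\in P$ with $\psi(y)=\varphi(cyc^*)$. For $y\ge0$,
$$\varphi(cyc^*)\le K^2\varphi(y),\qquad\varphi(c^*yc)\le K^2\psi(c^*yc)=K^2\varphi(y).$$
Thus $b=c/K\in S(P)$. Each $c\tilde x_jc^*$ is a contraction in the finite algebra $P_\varphi$, so it equals $(u_j+u_j')/2$ for unitaries $u_j,u_j'\in P_\varphi$.

The required inequalities therefore have a solution in $P$. By richness, they have one in $M$. ∎

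### 3.6. The coding theorem

On $S^m$, put $d(x,y)=\max_i\|x_i-y_i\|_2$.

**Theorem 3.6.** *For every $m\ge1$ and $\varepsilon>0$ there is a formula $\delta_m(x;z)$ such that, in every rich $M$:*

1. *for every $z$, the function $\delta_m(\cdot\,;z)$ is 1-Lipschitz on $(S^m,d)$;*
2. *for every nonempty countable $X\subset S^m$, some $z$ satisfies*
$$|\delta_m(x;z)-d(x,X)|\le\varepsilon\qquad(x\in S^m).$$

In case 2 we say that $z$ **codes** $X$.

*Proof.* Take $K$ from Lemma 3.5 and define
$$\delta_m(x;z)=\inf_{y\in S}\Big(\max_{1\le i\le m}\Big\|x_i-\tfrac{K^2}2b^*\big(W(y;z_i)+W(y;z_i')\big)b\Big\|_2+L\gamma(y;z_0)\Big).$$
Here $z$ lists $b,z_0,z_i,z_i'$, and $L$ is a Lipschitz constant in $y$ for the maximum. Assertion 1 is immediate.

For assertion 2, enumerate $X$ by $\mathbb N$, allowing repetitions. Apply Lemma 3.5 simultaneously to all coordinates of all its members. This gives $b$ and $2m$ sequences of unitaries. Choose $z_i,z_i'$ for these sequences by Lemma 3.4, and choose $z_0$ by Lemma 3.3.

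By (1), $\delta_m(x;z)$ is the infimum of the maximum over $y=\zeta\lambda_g$. At such a $y$, the maximum is within $\varepsilon$ of the distance from $x$ to the $g(0)$-th member of $X$. Since $g(0)$ ranges over $\mathbb N$, assertion 2 follows. ∎

## 4. Second-order arithmetic

Keep $M$ rich, and fix $\varepsilon=10^{-3}$. For $a<b$, let $\chi_{a,b}$ equal $1$ on $(-\infty,a]$, equal $0$ on $[b,\infty)$, and be linear in between.

A sentence must quantify over all parameters, including those that code nothing. We therefore give each parameter a weight in $[0,1]$. Positive weight will guarantee that it defines a discrete set or relation, and the codes we need will have weight $1$.

### Domains

Put
$$\mu_z(x)=\chi_{2\varepsilon,3\varepsilon}(\delta_1(x;z)),\qquad D_z=\{x\in S:\mu_z(x)>0\}.$$
Abbreviate $\delta_1(x;z)$ to $\delta(x)$. Let $V(z)=\chi_{0,\varepsilon}(\max(e_1,e_2,e_3))$, where
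$$\begin{aligned}
e_1&=\inf_x\delta(x)-\varepsilon,\\
e_2&=\sup_{x,y}\min\{4\varepsilon-\delta(x),\ 4\varepsilon-\delta(y),\ d(x,y)-10\varepsilon,\ 1-10\varepsilon-d(x,y)\},\\
e_3&=\sup_x\min\big\{4\varepsilon-\delta(x),\ \inf_y\max\{\delta(y)-\varepsilon,\ d(x,y)-10\varepsilon\}\big\}.
\end{aligned}$$

Suppose $V(z)>0$, so that each $e_i<\varepsilon$. Then:

- By $e_1$, the set $D_z$ is nonempty.
- By $e_2$, any two points of $D_z$ are at distance less than $11\varepsilon$ or greater than $1-11\varepsilon$. So $d(x,y)<11\varepsilon$ is an equivalence relation on $D_z$. Call the quotient $A_z$.
- By $e_3$, every class contains a point with $\mu_z=1$.

Suppose instead that $z$ codes a countable 1-separated set $X$. Then $\delta\le\varepsilon$ on $X$, and $\delta(x)<4\varepsilon$ implies $d(x,X)<5\varepsilon$. Hence each $e_i\le0$, so $V(z)=1$. Moreover, $X$ is a set of representatives for $A_z$.

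### Relations

For $m\in\{1,3\}$, put
$$\begin{aligned}
V_m(z,w)&=1-\sup_{x\in S^m}\min\Big\{\mu_z(x_1),\dots,\mu_z(x_m),\ \chi_{1/4,3/8}\big(|\delta_m(x;w)-\tfrac12|\big)\Big\},\\
r_m(x;w)&=\chi_{1/3,2/3}(\delta_m(x;w)).
\end{aligned}$$

**Lemma 4.1.** *Suppose $V(z)>0$.*

1. *If $V_m(z,w)>0$, then on $D_z^m$ the function $r_m(\cdot\,;w)$ is $\{0,1\}$-valued and depends only on the classes of its arguments. It thus defines a relation on $A_z$.*
2. *Every nonempty countable subset of $A_z^m$ is defined in this way by some $w$ with $V_m(z,w)=1$.*

*Proof.* (1) If every coordinate of $x$ has weight $1$, then $\delta_m(x;w)\notin[1/4,3/4]$. Every tuple of classes has such a representative. Changing representatives changes $\delta_m$ by less than $11\varepsilon<1/12$.

(2) Choose one representative tuple for each member of the relation, and let $w$ code this set. On $D_z^m$, the value of $\delta_m(\cdot\,;w)$ is at most $12\varepsilon$ on the relation and at least $1-12\varepsilon$ off it. ∎

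### Proof of Theorem B

Write second-order arithmetic with ternary relations for addition and multiplication. We may assume that every set quantifier has the form $\exists X((\exists x\ x\in X)\wedge\cdots)$, since the case $X=\varnothing$ can be split off effectively.

Use parameters $p=(z,w_+,w_\times)$ and one tuple $w_X$ for each set variable $X$. Translate each arithmetic formula $\alpha$ into a $[0,1]$-valued formula $\alpha^*$ as follows. Addition and multiplication become $r_3(\cdot\,;w_+)$ and $r_3(\cdot\,;w_\times)$, and
$$\begin{aligned}
(x=y)^*&=\chi_{1/3,2/3}(d(x,y)),&(x\in X)^*&=r_1(x;w_X),\\
(\neg\alpha)^*&=1-\alpha^*,&(\alpha\wedge\beta)^*&=\min(\alpha^*,\beta^*),\\
(\exists x\,\alpha)^*&=\sup_x\min(\mu_z(x),\alpha^*),\quad&(\exists X\,\alpha)^*&=\sup_{w_X}\min(V_1(z,w_X),\alpha^*).
\end{aligned}$$
Let
$$G(p)=\min\{V(z),V_3(z,w_+),V_3(z,w_\times)\}.$$

If $G(p)>0$, then $p$ defines a structure $\mathfrak A_p$ on $A_z$. Assign free number variables in $D_z$, and assign free set variables tuples with $V_1>0$. Induction on formulas gives:

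**(i)** If $\alpha$ has no set quantifiers, then $\alpha^*$ is its truth value in $\mathfrak A_p$.

**(ii)** If $A_z$ is countable, the same holds for every $\alpha$, with full second-order semantics.

Indeed, at a quantifier step, a candidate of weight zero contributes zero, and a candidate of positive weight represents an actual element or subset. Every element has a representative of weight $1$. By Lemma 4.1, so does every nonempty countable subset.

Let $\mathrm{PA}^-$ be a sentence axiomatizing the nonnegative parts of discretely ordered commutative rings, with $0$, $1$ and $<$ defined from the operations. Let $\mathrm{Ind}$ say that no proper subset contains $0$ and is closed under successor. Define
$$\Theta_\alpha=\sup_p\min\{G(p),\ (\mathrm{PA}^-)^*,\ \mathrm{Ind}^*,\ \alpha^*\}.$$

Suppose $\alpha$ is true. Code the countably infinite 1-separated set $\lambda(\Lambda)$, together with relations making it a copy of $(\mathbb N,+,\times)$. Then $G(p)=1$, and (ii) gives $\Theta_\alpha^M=1$.

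Conversely, suppose the minimum is positive at some $p$. By (i), $\mathfrak A_p\models\mathrm{PA}^-$. Its standard part is countable, so it is defined by some $w$ with $V_1(z,w)=1$. If the standard part were proper, this $w$ would give $\mathrm{Ind}^*=0$, again by (i). Hence $\mathfrak A_p\cong\mathbb N$, and (ii) shows that $\alpha$ is true.

Thus $\Theta_\alpha$ has the required value in every rich algebra. Lemma 2.1 finishes the proof. ∎

### An explicit separating sentence

**Proposition 4.2.** *The sentence*
$$\Xi=\sup_{a,p}\min\Big\{G(p),\ (\mathrm{PA}^-)^*,\ \inf_x\max\big(1-\mu_z(x),\ \chi_{1/20,1/10}(F(x;a))\big)\Big\}$$
*has value $1$ in every rich algebra, and value $0$ in $R$ and $R_\infty$.*

*Proof.* In a rich algebra, let $a$ generate a copy of $L\Gamma$ in the centralizer. Let $p$ code arithmetic on its set of group unitaries. Every $x\in D_z$ is within $4\varepsilon$ of that set, so $F(x;a)\le8\varepsilon$. Hence $\Xi=1$.

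Write $R$ or $R_\infty$ as the infinite tensor power of a matrix algebra with a faithful state. The choice of state on $R_\infty$ does not affect its theory, by (P4). Let $B_n$ be the product of the first $n$ tensor factors. Given $a$, choose $n$ with
$$4\kappa\sum_s\|a_s-E_{B_n}a_s\|_2\le1/10.$$

Let $u_k$ be the unitary exchanging factors $n+1,\dots,n+k$ with factors $n+k+1,\dots,n+2k$. It lies in the centralizer and commutes with $B_n$. If $F(x;a)<1/10$, then $\|[x,u_k]\|_2\le1/5$ for all $k$. Since $u_kxu_k^*\to E_{B_n}x$ weakly in $L^2$, we obtain $\|x-E_{B_n}x\|_2\le1/5$.

Suppose the minimum in $\Xi$ is positive at $(a,p)$. Assertion (i) does not use richness, so $\mathfrak A_p\models\mathrm{PA}^-$ and $A_z$ is infinite. Representatives of weight $1$ form an infinite $(1-11\varepsilon)$-separated set on which $F(\cdot\,;a)<1/10$. This set lies within $1/5$ of the compact set $\operatorname{Ball}(B_n)$, which is impossible. ∎

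## 5. Counting theories

A set of integers is **analytical** if it is definable without parameters in second-order arithmetic. We use three classical facts; see [Mo].

- True second-order arithmetic is not analytical (Tarski).
- If $\mathbf t$ is analytical, then its hyperjump, a complete $\Pi^1_1(\mathbf t)$ set, is analytical but not $\Delta^1_1(\mathbf t)$.
- A $\Sigma^1_1(\mathbf t)$ subset of $2^{\mathbb N}$ with a member that is not $\Delta^1_1(\mathbf t)$ contains a nonempty perfect set (Harrison; [Mo, 4F.1]).

Identify the theory of $M$ with the set of pairs $(\theta,q)$, where $\theta\in\mathcal F$ is a sentence, $q\in\mathbb Q$ and $\theta^M>q$. Let
$$\mathbf t=\{(\theta,q):\theta^M\le q\text{ for all }M\in\mathcal K\}.$$

**Lemma 5.1.** *The set $\mathbf t$ and the finitely generic theory of $\mathcal K$ are analytical.*

*Proof.* By Löwenheim–Skolem, the definition of $\mathbf t$ need only quantify over separable spaces. Such a space is coded by a real listing a cyclic separating unit vector and a sequence of generating operators on a separable Hilbert space.

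The usual definitions of the generated algebra, its sorts, its state and its modular operator quantify only over numbers, vectors, operators and sequences of these. They are therefore expressible in second-order arithmetic. Given dense sequences in the sorts, the values of all formulas of $\mathcal F$ on these sequences form another real. It is uniquely specified by the recursive clauses for connectives and quantifiers. Thus evaluation of sentences in coded spaces is uniformly definable.

Traciality is definable. So is QWEP, since it means satisfying the universal theory of the explicit infinite tensor product $R_\infty$. Hence $\mathbf t$ is analytical.

The finitely generic value of $\theta$ is its enforceable value in the model-building game [G3; GH, §3.4]. Moves may be taken to have rational data, and $\mathbf t$ determines which moves are legal. Strategies and plays are then reals. The assertion that some strategy enforces $\theta>q$ is therefore a single second-order formula in $(\theta,q)$. ∎

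**Lemma 5.2.** *The set of theories of separable e.c. members of $\mathcal K$ is $\Sigma^1_1(\mathbf t)$.*

*Proof.* Add countably many constants to each sort. A *condition* is a finite set of strict rational inequalities on $\mathcal F$-sentences with these constants. Satisfiability of a condition in $\mathcal K$ is decidable from $\mathbf t$. Indeed, $\{\theta_i(c)>0\}_i$ is satisfiable exactly when $(\sup_x\min_i\theta_i(x),0)\notin\mathbf t$.

Consider real-valued functions $v$ on these sentences such that:

**(a)** Every condition true of $v$ is satisfiable in $\mathcal K$.

**(b)** $v(\inf_x\theta(x))=\inf_cv(\theta(c))$, where $c$ ranges over the constants of the relevant sort, and likewise for suprema.

**(c)** If $\theta(y)$ is quantifier-free with constants, and $q<v(\inf_y\theta)$ is rational, then some quantifier-free condition true of $v$ is inconsistent in $\mathcal K$ with $\inf_y\theta<q$.

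With $v$ coded by rational cuts, these requirements are arithmetical in $v$ and $\mathbf t$.

By compactness and the Tarski–Vaught test, (a) and (b) say exactly that $v$ is the elementary diagram of a separable $M_v\in\mathcal K$ in which the constants are dense.

If (c) holds, no extension of $M_v$ lowers the value of an existential formula, so $M_v$ is e.c. If (c) fails for $\theta$ and $q$, compactness gives an extension in which $\inf_y\theta\le q$, so $M_v$ is not e.c.

Quantifying existentially over $v$ proves the lemma. ∎

### Proof of Theorem A

Let $Z$ be the hyperjump of $\mathbf t$. By Lemma 5.1, it is defined by a second-order formula $\alpha(x)$. For $e\in\mathbb N$, let $\alpha_e$ be
$$\exists x_0\cdots\exists x_e\Big(x_0=0\ \wedge\ \bigwedge_{i<e}x_{i+1}=x_i+1\ \wedge\ \alpha(x_e)\Big).$$
For $M\in\mathcal K$, put $Z(M)=\{e:\Theta_{\alpha_e}^M>1/2\}$. By Lemma 5.2, the set
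$$\mathcal Z=\{Z(M):M\in\mathcal K\text{ is separable and e.c.}\}$$
is $\Sigma^1_1(\mathbf t)$.

A separable elementary substructure of an infinitely generic algebra is e.c. So Theorem B gives $Z\in\mathcal Z$. Since $Z$ is not $\Delta^1_1(\mathbf t)$, Harrison's theorem shows that $\mathcal Z$ has cardinality $2^{\aleph_0}$. Choosing one algebra for each member of $\mathcal Z$ gives the required family.

Each $\Theta_{\alpha_e}$ is equivalent to a supremum of a finite minimum of formulas taken, up to renaming variables, from a fixed finite list. These formulas have prenex forms, because their quantified subformulas are combined using only sums, minima, maxima and monotone unary functions. Pad the prenex forms to a common quantifier pattern beginning with $\sup$, and merge corresponding blocks. This shows that all $\Theta_{\alpha_e}$ are equivalent to $\forall_n$-sentences for a single $n$.

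Finally, suppose two members of the family have ultrapowers that are isomorphic as von Neumann algebras. In the tracial classes, the isomorphism preserves the unique trace. In the other classes, the ultrapowers are III₁ factors [GH, §4.1]. After a further ultrapower along $\omega$, (P4) lets us make the isomorphism state-preserving. In either case the two members are elementarily equivalent, so they are the same member. ∎

### Proof of Corollary C

By Theorem B and Tarski's theorem, the infinitely generic theory is not analytical. The finitely generic theory is analytical by Lemma 5.1, so the two differ. The assertions about $R$ and $R_\infty$ follow from Proposition 4.2 and Lemma 2.1. ∎

## 6. Proof of Proposition D

Let $M=P\bar\otimes Q$ be e.c., with $Q$ full. We may assume that $\varphi$ is a product state. This is automatic in the tracial classes. In the other classes, existential closedness does not depend on the state [GH, Propositions 3.3 and 3.8].

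Embed $(M\bar\otimes M)\rtimes\mathbb Z/2$ in an ultrapower $M^{\mathcal U}$ over $M=M\otimes1$. The flip gives a unitary $u$ in the centralizer with
$$uQu^*\subset Q'\cap M^{\mathcal U}=P^{\mathcal U}.$$
The equality is the spectral gap theorem for full tensor factors of Houdayer, Marrakchi and Verraedt, as stated in [GH, §2.3].

Represent $u$ by elements $u_i\in S(M)$. Define normal completely positive contractions
$$\Phi_i:Q\to P,\quad\Phi_i(x)=E_P(u_ixu_i^*),\qquad\Psi_i:P\to Q,\quad\Psi_i(y)=E_Q(u_i^*yu_i).$$
The inclusion above implies that $\Psi_i\Phi_i(x)\to x$ strongly along $\mathcal U$ for every $x\in Q$.

By Kaplansky's theorem, each $u_i$ is a \*-strong limit of contractions $w=\sum_{k=1}^ma_k\otimes b_k$ in the algebraic tensor product. For such $w$, the contraction
$$x\mapsto E_P(wxw^*)=\sum_{k,l}\varphi(b_kxb_l^*)\,a_ka_l^*$$
factors through $M_m(\mathbb C)$ by normal completely positive maps.

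So the identity of $Q$ is a point-ultraweak limit of completely positive contractions factoring through matrix algebras. Thus $Q$ is amenable. An amenable full factor is of type I [GH, §2.3]. ∎
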